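\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diam}{diam}

\title{The prescribed Jacobian equation in arbitrary domains and a Whitney extension theorem for volume-preserving maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we consider the equation $\det\nabla X=f$ in an arbitrary open set $\Omega\subsetneq\R^n$, with $X$ equal to the identity outside $\Omega$. The density $f$ is H\"older continuous at the scale of the distance to the boundary, and it need not be close to $1$. We prove that a bi-Lipschitz solution exists if and only if the linear equation $\dv v=f-1$ has a Lipschitz solution vanishing outside $\Omega$, and that both properties amount to an explicit weighted inequality. This characterizes the bounded domains in which the theorem of Dacorogna and Moser holds in the bi-Lipschitz class. Among simply connected plane domains they are exactly the John domains. By the same method we find a necessary and sufficient condition for a Whitney jet on an arbitrary compact set to extend to a volume-preserving diffeomorphism of a neighborhood, in each of the classes $C^m$, $C^{m,\alpha}$ and $C^\infty$, with no loss of regularity.
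\end{abstract}

\tableofcontents

\section{Introduction}
We are interested in maps whose Jacobian is prescribed in an open set $\Omega\subsetneq\R^n$, $n\geq 2$, and whose values are prescribed on the complement. We write
\[
K=\R^n\setminus\Omega,\qquad d(x)=\dist(x,K).
\]
No regularity is required of $\p\Omega$, and $\Omega$ may have infinitely many components.

\subsection{Presentation of the problem}
Given a positive density $f$, the first question is the solvability of the Dirichlet problem
\begin{equation}\label{pb}
\det\nabla X=f\quad\text{in }\Omega,\qquad X=\Id\quad\text{on }K.
\end{equation}
We make two hypotheses on $f$, in which $0<\alpha<1$, $\Lambda\geq1$ and $H\geq 0$ are arbitrary:
\begin{description}
\item[H1] $\Lambda^{-1}\leq f\leq\Lambda$ in $\Omega$.
\item[H2] $|f(x)-f(y)|\leq H\,\big(|x-y|/d(x)\big)^\alpha$ whenever $x\in\Omega$ and $|x-y|\leq d(x)/2$.
\end{description}
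If $\Omega$ is bounded, every positive $f\in C^{0,\alpha}(\overline\Omega)$ satisfies them.

The second question is an extension problem. A diffeomorphism $F$ is given, and we look for a diffeomorphism $X$ of the same regularity such that
\begin{equation}\label{pbext}
\det\nabla X=1\quad\text{in }\Omega,\qquad X\text{ and }F\text{ have the same jet outside }\Omega.
\end{equation}
One may think of a solid undergoing the deformation $F$, and of an incompressible medium which fills $\Omega$.

In a bounded smooth domain the total volume is the only global obstruction. In a rough domain there are others. A Lipschitz map which fixes $K$ displaces a point $x$ by at most a multiple of $d(x)$, so it can push only a limited volume through a narrow passage. We show that this limitation accounts for all the obstructions.

\subsection{Main results and contributions}
The answer for problem \eqref{pb} is the following.

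\begin{theorem}\label{thA}
Let $\Omega\subsetneq\R^n$ be open and let $f$ satisfy {\bf H1}--{\bf H2}. The following assertions are equivalent.
\begin{itemize}
\item[(i)] Problem \eqref{pb} has a solution which is a bi-Lipschitz homeomorphism of $\R^n$ and a $C^{1,\alpha}_{\rm loc}$-diffeomorphism of $\Omega$.
\item[(ii)] Problem \eqref{pb} has a Lipschitz solution, the equation holding almost everywhere.
\item[(iii)] There is a Lipschitz vector field $v$ on $\R^n$ such that $\dv v=f-1$ in $\Omega$ and $v=0$ on $K$.
\item[(iv)] There is a constant $A$ such that
\begin{equation}\label{condA}
\left|\int_\Omega(f-1)\varphi\right|\leq A\int_\Omega d\,|\nabla\varphi|\qquad\text{for all }\varphi\in C_c^\infty(\Omega).
\end{equation}
\end{itemize}
\end{theorem}

For problem \eqref{pbext}, let $\CC$ be one of the classes $C^m$, $C^{m,\beta}$ or $C^\infty$, where $m\geq1$ and $0<\beta\leq1$. The \emph{jet} of a map is the family of its derivatives of order at most $m$, or of all orders if $\CC=C^\infty$. A \emph{gauge} for $\CC$ is a nondecreasing function $\sigma:(0,\infty)\to(0,\infty)$ such that, as $r\to0$,
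\[
\sigma(r)=o(r^m)\ \text{ for }C^m,\qquad
\sigma(r)=O(r^{m+\beta})\ \text{ for }C^{m,\beta},\qquad
\sigma(r)=O(r^k)\ \forall k\ \text{ for }C^\infty.
\]

\begin{theorem}\label{thB}
Let $\Omega$ be a bounded open set and $N$ an open neighborhood of $\overline\Omega$. Let $F:N\to F(N)$ be an orientation-preserving diffeomorphism of class $\CC$. Then problem \eqref{pbext} is solved by a diffeomorphism $X:N\to F(N)$ of class $\CC$ if and only if there is a gauge $\sigma$ for $\CC$ such that
\begin{equation}\label{condB}
\left|\int_\Omega(\det\nabla F-1)\varphi\right|\leq\int_\Omega\sigma(d)\,|\nabla\varphi|\qquad\text{for all }\varphi\in C_c^\infty(\Omega).
\end{equation}
\end{theorem}

Corollary \ref{corW} gives the version for a Whitney jet on a compact set. In John domains, and in particular in Lipschitz domains, the two inequalities reduce to the obvious necessary conditions (Corollary \ref{corJ}). Theorem \ref{thC} identifies the bounded domains in which \eqref{pb} is solvable for all densities of mean $1$.

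Problem \eqref{pb} goes back to Moser \cite{Moser}. Dacorogna and Moser \cite{DM} solved it with optimal H\"older regularity in smooth domains. For a class of non-smooth domains they obtained solutions which are only asserted to be continuous up to the boundary. We refer to \cite{CDK,RY} for the later theory, to \cite{Teixeira} for densities equal to $1$ near the boundary, and to \cite{BMPR} for smooth densities on manifolds with corners. Conservative approximation and extension in the class $C^1$ are studied in \cite{Avila}. To our knowledge, no necessary and sufficient condition was available for \eqref{pb} in a general open set, nor for the volume-preserving analogue of Whitney's theorem \cite{Whitney} on a general compact set.

Much more is known about the linear equation. It is solved in John domains in \cite{ADM}, and its solvability is related to weighted Poincar\'e inequalities and to the John condition in \cite{DMRT,JKK}. We use two devices from this theory: duality, and the decomposition of a function into pieces of mean zero on a Whitney covering, as in \cite{DRS,DMRT}. The principle that a bounded flow is all that one needs for a bi-Lipschitz correction is due, for discrete spaces, to Whyte \cite{Whyte}.

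Our contribution is the passage to the nonlinear equations with no smallness and no geometric assumption. As in \cite{DM}, we combine a contraction with Moser's flow. A contraction for a nonlinear divergence problem, whose compatibility condition is supplied by the Piola identity, is also used in \cite{Court} to extend the deformation of a solid to a smooth fluid domain. These arguments rest on a bounded right inverse of the divergence, which a general domain does not have. We replace it with an operator which acts on a function \emph{together with} a possibly rough primitive of it, and whose norm does not depend on $\Omega$. The Piola identity provides such a primitive, with the right size near $K$, for each nonlinear error that occurs.

\paragraph{The choice of the class of densities}\hfill\\
Some interior regularity of $f$ is indispensable, since there are continuous positive functions which are not Jacobians of bi-Lipschitz maps \cite{BK,McMullen}. Hypothesis {\bf H2} is scale invariant and does not force $f$ to have boundary values. We use this freedom in Corollary \ref{corS}. Apart from that plane case, we do not treat \eqref{pbext} for a map $F$ which is merely bi-Lipschitz.

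\subsection{Plan}
Section \ref{secdef} contains the notation and three elementary lemmas. The linear problem is solved in section \ref{seclin}. Theorems \ref{thA} and \ref{thB} are proved in sections \ref{secA} and \ref{secB}, and their geometric consequences are drawn in section \ref{secgeo}. The proofs of some auxiliary results are postponed to Appendices A and B.

\section{Definitions, notation and basic properties}\label{secdef}
\subsection{Functional setting}
Given a parameter $0<\varepsilon\leq1/100$, we set
\[
\delta=\varepsilon d,\qquad B_x=B(x,\delta(x)),\qquad \lambda B_x=B(x,\lambda\delta(x)).
\]
The function $\delta$ is $\frac1{100}$-Lipschitz. The ball $50B_x$ is compactly contained in $\Omega$, and $\frac12\delta(x)\leq\delta\leq\frac32\delta(x)$ on it. On a ball $B$ of radius $r$ we use the scaled H\"older norm
\[
|g|_{k,\alpha;B}=\sum_{j=0}^k r^j\sup_B|\nabla^jg|+r^{k+\alpha}[\nabla^kg]_{C^{0,\alpha}(B)}.
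\]
We have $|g|_{k,\alpha;8B_x}\leq C\sup_{y\in8B_x}|g|_{k,\alpha;B_y}$, with $C$ independent of $\varepsilon$ and $\Omega$.

A \emph{modulus} is a nondecreasing concave function $\omega:(0,\infty)\to(0,\infty)$ with $\omega(0^+)=0$. Thus $\omega(r)/r$ is nonincreasing.

We fix a Whitney partition of unity, whose construction is recalled in Appendix A. It consists of balls $B_i=B_{x_i}$, of radii $\delta_i$, and of nonnegative functions $\chi_i\in C_c^\infty(B_i)$ such that
\begin{equation}\label{partition}
\sum_i\chi_i=1\ \text{ in }\Omega,\qquad|\nabla^j\chi_i|\leq C_j\delta_i^{-j},\qquad\int\chi_i\geq c\,\delta_i^n.
\end{equation}
Each $B_x$ meets at most $C$ of the balls $4B_i$. For those indices $\delta_i\approx\delta(x)$ and $B_i\subset8B_x$. If $B_i$ meets $B_j$, then $\overline{B_j}\subset4B_i$. None of these constants depends on $\varepsilon$ or $\Omega$. We put $b_i=\chi_i/\int\chi_i$.

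\subsection{Basic properties}
\begin{lemma}\label{piola}
Let $F,G:\Omega\to\R^n$ be locally Lipschitz, and let $F_t=F+t(G-F)$. Then, in the sense of distributions,
\[
\det\nabla G-\det\nabla F=\dv P,\qquad P=\Big(\int_0^1(\cof\nabla F_t)^T\,dt\Big)(G-F).
\]
In particular $|P|\leq C(n)L^{n-1}|G-F|$ if $|\nabla F|\leq L$ and $|\nabla G|\leq L$.
\end{lemma}

\begin{proof}
For smooth maps, $\p_t\det\nabla F_t=\cof\nabla F_t:\nabla(G-F)$. The rows of $\cof\nabla F_t$ are divergence-free by the Piola identity, and it suffices to integrate in $t$. The general case follows by mollification and dominated convergence.
\end{proof}

\begin{lemma}\label{dual}
Let $g\in L^1_{\rm loc}(\Omega)$. Let $\mu$ be a measurable weight which lies, locally in $\Omega$, between positive constants. Then $|\int g\varphi|\leq\int\mu|\nabla\varphi|$ for all $\varphi\in C_c^\infty(\Omega)$ if and only if $g=\dv V$ for a field $V$ with $|V|\leq\mu$.

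If this holds, and if $\Omega$ and $g$ are bounded and $\mu\leq Cd$, then the inequality extends to all bounded locally Lipschitz functions $\varphi$. In that case $\int_Ug=0$ for each component $U$ of $\Omega$.
\end{lemma}

\begin{proof}
The existence of $V$ clearly implies the inequality. Conversely, the functional $\nabla\varphi\mapsto-\int g\varphi$ has norm at most $1$ on a subspace of $L^1(\mu\,dx;\R^n)$, and the Hahn--Banach theorem provides $V$.

For the second part, test $g=\dv V$ with $\varphi\eta_r$, where $\eta_r=\min\{1,(d/r-1)_+\}$. The term containing $\nabla\eta_r$ is at most $C\sup|\varphi|\,|\{r<d<2r\}|$, which tends to $0$ with $r$. The last assertion is the case $\varphi=\mathbf 1_U$.
\end{proof}

The next lemma is proved in Appendix A.

\begin{lemma}\label{zero}
Let $u$ be defined in $\Omega$ and extended by $0$ on $K$.
\begin{itemize}
\item[(a)] If $u$ is locally Lipschitz in $\Omega$, with $|u|\leq Md$ and $|\nabla u|\leq M$, then $u$ is $M$-Lipschitz in $\R^n$.
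\item[(b)] Let $\omega$ be a modulus, and let $u\in C^m(\Omega)$ satisfy $|\nabla^ju|\leq Md^{m-j}\omega(d)$ for $j\leq m$. Assume that
\begin{equation}\label{locmod}
|\nabla^mu(x)-\nabla^mu(y)|\leq M\omega(|x-y|)\qquad\text{for }|x-y|\leq d(x)/2.
\end{equation}
Then $u\in C^m(\R^n)$, its jet vanishes on $K$, and $\nabla^mu$ has modulus of continuity $6M\omega$. Moreover \eqref{locmod} holds, for some $M$, as soon as $|\nabla^{m+1}u|\leq C\omega(d)/d$.
\end{itemize}
\end{lemma}

\section{The nonhomogeneous linear problem}\label{seclin}
\subsection{The main result for the divergence equation}
We use the Bogovski\u{\i} operator of the unit ball. It is linear. It sends a function $g\in C^{k,\alpha}(\R^n)$, $0<\alpha<1$, of mean zero and with compact support in the ball, to a field with compact support in the ball and divergence $g$. The $C^{k+1,\alpha}$-norm of this field is at most $C(n,k,\alpha)\|g\|_{C^{k,\alpha}}$; see \cite{CM}, where the operator is shown to be pseudodifferential of order $-1$. We denote by $\mathcal B_i$ its rescaled copy on $4B_i$.

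\begin{proposition}\label{linear}
There is a linear operator $T$, defined on the pairs $(g,V)$ such that $g\in C^{0,\alpha}_{\rm loc}(\Omega)$, $V\in L^\infty_{\rm loc}(\Omega;\R^n)$ and $\dv V=g$, which satisfies $\dv T(g,V)=g$. If $g\in C^{k,\alpha}_{\rm loc}(\Omega)$, then for all $x\in\Omega$
\begin{equation}\label{estT}
|T(g,V)|_{k+1,\alpha;B_x}\leq C\Big(\delta(x)\,|g|_{k,\alpha;8B_x}+\|V\|_{L^\infty(8B_x)}\Big).
\end{equation}
The constant $C$ depends only on $n$, $k$ and $\alpha$.
\end{proposition}

\begin{proof}
We measure the flux of $V$ between two balls by
\[
a_{ij}=\int V\cdot(\chi_j\nabla\chi_i-\chi_i\nabla\chi_j).
\]
Then $a_{ij}=-a_{ji}$, and $a_{ij}=0$ unless $B_i$ meets $B_j$. Moreover
\[
|a_{ij}|\leq C\delta_i^{n-1}\|V\|_{L^\infty(B_i)},\qquad\sum_ja_{ij}=\int V\cdot\nabla\chi_i=-\int\chi_ig.
\]
Hence the function
\[
g_i=\chi_ig+\frac12\sum_ja_{ij}(b_i+b_j)
\]
has compact support in $4B_i$ and mean zero. By antisymmetry, $\sum_ig_i=g$. From \eqref{partition} we get
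\[
|g_i|_{k,\alpha;4B_i}\leq C\Big(|g|_{k,\alpha;B_i}+\delta_i^{-1}\|V\|_{L^\infty(B_i)}\Big).
\]
We set $T(g,V)=\sum_i\mathcal B_ig_i$. By scaling, $|\mathcal B_ig_i|_{k+1,\alpha;4B_i}\leq C\delta_i|g_i|_{k,\alpha;4B_i}$. Summing over the boundedly many $i$ such that $4B_i$ meets $B_x$ gives \eqref{estT}.
\end{proof}

\subsection{The associated flow}
The following is Moser's argument \cite{Moser}.

\begin{lemma}\label{flow}
Let $\rho\in C^1(\Omega)$ lie between positive constants, and let $v\in C^1(\Omega;\R^n)$ satisfy $\dv v=\rho-1$. For $0\leq t\leq1$ set
\[
w_t=-\frac{v}{1+t(\rho-1)}\ \text{ in }\Omega,\qquad w_t=0\ \text{ on }K.
\]
Assume that the fields $w_t$ are $M$-Lipschitz. Then the time-one map $Y$ of their flow is an $e^M$-bi-Lipschitz homeomorphism of $\R^n$. It is the identity on $K$, and
\[
\rho(Y)\det\nabla Y=1\quad\text{in }\Omega.
\]
\end{lemma}

\begin{proof}
The flow $Y_t$ exists and is bi-Lipschitz by Gr\"onwall's lemma. It fixes the points of $K$, so it maps $\Omega$ onto itself. The function $\rho_t=1+t(\rho-1)$ satisfies $\p_t\rho_t+\dv(\rho_tw_t)=0$ in $\Omega$. By Liouville's formula, $\rho_t(Y_t)\det\nabla Y_t$ does not depend on $t$.
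\end{proof}

\begin{remark}\label{regflow}
We shall use the classical results on the dependence of a flow on the initial point. If $\rho$ and $v$ are $C^{1,\alpha}_{\rm loc}$, or $C^\infty$, in $\Omega$, then so are $Y$ and $Y^{-1}$. If $\Omega$ is bounded and $w_t$, $\p_tw_t$ are bounded in $\CC(\R^n)$, then $Y$ is a diffeomorphism of class $\CC$. If in addition the jet of $w_t$ vanishes on $K$, then $Y$ has the jet of the identity on $K$.
\end{remark}

\section{Existence for the Dirichlet problem}\label{secA}
\subsection{Statement}
In Theorem \ref{thA}, assertion (i) obviously implies (ii). If (ii) holds, then $|X-\Id|\leq Cd$, and Lemma \ref{piola} gives (iv). If (iii) holds, then $|v|\leq Cd$, and (iv) follows again.

If (iv) holds, Lemma \ref{dual} gives a field $V$ such that
\begin{equation}\label{V}
\dv V=f-1,\qquad|V|\leq Ad.
\end{equation}
With $\varepsilon=1/100$, the field $v=T(f-1,V)$ satisfies $|v|\leq Cd$ and $|\nabla v|\leq C$. Lemma \ref{zero}(a) then yields (iii). Theorem \ref{thA} is thus reduced to the following statement.

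\begin{proposition}\label{propA}
Assume {\bf H1}, {\bf H2} and \eqref{condA}. Then assertion (i) of Theorem \ref{thA} holds. The Lipschitz constants of $X$ and $X^{-1}$ depend only on $n,\alpha,\Lambda,H,A$, and not on $\Omega$.
\end{proposition}

\subsection{Proof}
We first remove the oscillations of $f$ below the scale $\delta$ by a contraction. The remaining density is differentiable, and we treat it by a flow.

\subsubsection{Preliminary estimates}
Let us set
\[
f_i=\int b_if,\qquad q=\sum_i\frac{\chi_i}{f_i},\qquad h_i=\chi_i\Big(\frac f{f_i}-1\Big).
\]
The function $q$ is smooth, with $\Lambda^{-1}\leq q\leq\Lambda$ and $|\nabla q|\leq C\Lambda/\delta$. Each $h_i$ has mean zero, and $\sum_ih_i=fq-1$. Hypothesis {\bf H2} gives $|h_i|_{0,\alpha;4B_i}\leq C\Lambda H\varepsilon^\alpha$.

Let $E$ be the Banach space of the fields $z$ on $\Omega$ for which
\[
\|z\|_E=\sup_{x\in\Omega}\delta(x)^{-1}|z|_{1,\alpha;B_x}
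\]
is finite. The field $z_0=\sum_i\mathcal B_ih_i$ satisfies
\begin{equation}\label{z0}
\dv z_0=fq-1,\qquad\|z_0\|_E\leq C_0\Lambda H\varepsilon^\alpha,
\end{equation}
where $C_0=C_0(n,\alpha)$.

\subsubsection{The fixed point}
Write $\det(I+\nabla z)=1+\dv z+Q(\nabla z)$. The polynomial $Q$ contains only terms of degree at least $2$. Lemma \ref{piola}, applied to $\Id$ and $\Id+z$, shows that
\[
Q(\nabla z)=\dv W(z),\qquad W(z)=\Big(\int_0^1\cof(I+t\nabla z)^T\,dt-I\Big)z.
\]
We can therefore define
\[
\mathcal N(z)=z_0-T\big(Q(\nabla z),W(z)\big).
\]
If $\|z\|_E\leq r$ and $\|z'\|_E\leq r$, with $r\leq1$, then for every $x\in\Omega$
\[
|Q(\nabla z)-Q(\nabla z')|_{0,\alpha;8B_x}+\delta(x)^{-1}\sup_{8B_x}|W(z)-W(z')|\leq Cr\|z-z'\|_E.
\]
By \eqref{estT} we obtain $\|\mathcal N(z)-\mathcal N(z')\|_E\leq C_1r\|z-z'\|_E$, where $C_1=C_1(n,\alpha)\geq1$ is independent of $\varepsilon$.

We take $r=1/(2C_1)$, and then fix $\varepsilon$ so that $C_0\Lambda H\varepsilon^\alpha\leq r/2$. Since $\mathcal N(0)=z_0$, the map $\mathcal N$ is a contraction of the closed ball of radius $r$ in $E$. Let $z$ be its fixed point, extended by $0$ on $K$.

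By Lemma \ref{zero}(a), $z$ is $\frac12$-Lipschitz. Hence $Z=\Id+z$ is a $2$-bi-Lipschitz homeomorphism of $\R^n$ which is the identity on $K$. It is a $C^{1,\alpha}_{\rm loc}$-diffeomorphism of $\Omega$, and $d/2\leq d\circ Z\leq2d$. Taking the divergence of $z=\mathcal N(z)$, we find
\begin{equation}\label{detZ}
\det\nabla Z=fq\quad\text{in }\Omega.
\end{equation}

\subsubsection{The remaining density}
From now on the constants depend on $n,\alpha,\Lambda,H,A$. Let $\rho=(1/q)\circ Z^{-1}$. Then $\rho\in C^{1,\alpha}_{\rm loc}(\Omega)$, $\Lambda^{-1}\leq\rho\leq\Lambda$ and $|\nabla\rho|\leq C/d$.

For $\varphi\in C_c^\infty(\Omega)$, we change variables and use \eqref{detZ}, \eqref{V} and \eqref{z0}:
\[
\left|\int(\rho-1)\varphi\right|=\left|\int(f-fq)\,\varphi\circ Z\right|=\left|\int(V-z_0)\cdot\nabla(\varphi\circ Z)\right|\leq C\int d\,|\nabla\varphi|.
\]
By Lemma \ref{dual}, $\rho-1=\dv V'$ with $|V'|\leq Cd$. By Proposition \ref{linear}, the field $v=T(\rho-1,V')$ belongs to $C^{1,\alpha}_{\rm loc}(\Omega)$ and satisfies $|v|\leq Cd$ and $|\nabla v|\leq C$.

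The corresponding fields $w_t$ of Lemma \ref{flow} satisfy
\[
|w_t|\leq Cd,\qquad|\nabla w_t|\leq C\big(|\nabla v|+|v||\nabla\rho|\big)\leq C.
\]
They are uniformly Lipschitz by Lemma \ref{zero}(a). Let $Y$ be the map given by Lemma \ref{flow}, so that $\det\nabla(Y^{-1})=\rho$, and set $X=Y^{-1}\circ Z$. Then $X=\Id$ on $K$, and
\[
\det\nabla X=\rho(Z)\,fq=f\quad\text{in }\Omega.
\]
The regularity of $X$ follows from Lemma \ref{flow} and Remark \ref{regflow}. This proves Proposition \ref{propA} and Theorem \ref{thA}. \qed

\section{Existence of volume-preserving extensions}\label{secB}
\subsection{Statement}
Suppose that $X$ solves \eqref{pbext}. Taylor's formula at a nearest point of $K$ shows that
\[
\sigma(r)=C\sup\{|X(x)-F(x)|:x\in\Omega,\ d(x)\leq r\}+e^{-1/r}
\]
is a gauge for $\CC$. If $C$ is large enough, Lemma \ref{piola} gives \eqref{condB}. The converse holds in a slightly stronger form.

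\begin{proposition}\label{propB}
In the setting of Theorem \ref{thB}, assume \eqref{condB}. Then \eqref{pbext} is solved by a diffeomorphism $X:N\to F(N)$ of class $\CC$ which is $C^\infty$ in $\Omega$.
\end{proposition}

\subsection{Preliminary results}
In this subsection $m$ is finite. We choose a modulus $\omega$ which is a modulus of continuity for $\nabla^mF$ on $\overline\Omega$, and such that
\[
r\leq\omega(r),\qquad\sigma(r)\leq r^m\omega(r)\qquad\text{for }0<r\leq\diam\Omega.
\]
If $\CC=C^{m,\beta}$ we take $\omega(r)=Cr^\beta$. If $\CC=C^m$ we take a concave majorant.

Applied directly to $\det\nabla F$, Moser's method would lose one derivative. To avoid this we first smooth $F$ inside $\Omega$.

\begin{lemma}\label{smooth}
If $\varepsilon$ is small enough, there is an orientation-preserving diffeomorphism $G:N\to F(N)$ of class $\CC$ which has the same jet as $F$ outside $\Omega$, is $C^\infty$ in $\Omega$, and satisfies there
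\begin{equation}\label{estG}
|G-F|\leq Cd^m\omega(d),\qquad|\nabla^jG|\leq C_jd^{m-j}\omega(d)\quad\text{for }j>m.
\end{equation}
\end{lemma}

\begin{proof}
Let $P_i$ be the Taylor polynomial of degree $m$ of $F$ at $x_i$. Set $G=\sum_i\chi_iP_i$ in $\Omega$ and $G=F$ elsewhere. On $B_i$ we have $|\nabla^j(P_i-F)|\leq C\delta_i^{m-j}\omega(\delta_i)$ for $j\leq m$. Since $G-F=\sum_i\chi_i(P_i-F)$, it follows that
\begin{equation}\label{close}
|\nabla^j(G-F)|\leq C\delta^{m-j}\omega(\delta)\qquad\text{for }j\leq m,
\end{equation}
with $C$ independent of $\varepsilon$. For $j>m$ we differentiate, in $B_k$, the identity $G-P_k=\sum_i\chi_i(P_i-P_k)$. This gives $|\nabla^jG|\leq C_j\delta^{m-j}\omega(\delta)$.

For fixed $\varepsilon$ we have thus proved \eqref{estG}. Both $F$ and $G$ satisfy \eqref{locmod}, so Lemma \ref{zero}(b) applies to $G-F$. Hence $G$ is of class $\CC$ and has the jet of $F$ outside $\Omega$.

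The map $e=(G-F)\circ F^{-1}$ vanishes outside the compact set $F(\overline\Omega)$, and extends by zero to a $C^1$ map of $\R^n$. By \eqref{close}, $|\nabla e|\leq1/2$ if $\varepsilon$ is small. Then $\Id+e$ is an orientation-preserving diffeomorphism of $\R^n$ which maps $F(N)$ onto itself, and $G=(\Id+e)\circ F$.
\end{proof}

We fix such an $\varepsilon$ and put $g=\det\nabla G-1$. By compactness of $\overline\Omega$, the function $1+g$ lies between positive constants in $\Omega$. From \eqref{condB}, \eqref{estG} and Lemmas \ref{piola} and \ref{dual} we obtain a field $V$ such that
\begin{equation}\label{VB}
\dv V=g,\qquad|V|\leq Cd^m\omega(d).
\end{equation}

\begin{lemma}\label{estg}
For every $j\geq0$ we have $|\nabla^jg|\leq C_jd^{m-1-j}\omega(d)$ in $\Omega$.
\end{lemma}

\begin{proof}
Let first $j\geq m$. Then $\nabla^jg$ is a sum of products of $n$ factors $\nabla^{1+k_l}G$, with $\sum_lk_l=j$. If all the $k_l$ are less than $m$, the product is bounded. This suffices because $\omega(d)\geq d$ and $d$ is bounded. Otherwise some factor, with $k_l\geq m$, is at most $Cd^{m-1-k_l}\omega(d)$, and every other factor $\nabla^{1+k}G$ is at most $Cd^{-k}$. The estimate follows.

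For $j<m$ we use the following inequality, valid for smooth functions $u$ on the unit ball $B$:
\[
\|u\|_{C^m(B)}\leq C\sup_B|\nabla^mu|+C\sup\Big\{\Big|\int u\varphi\Big|:\varphi\in C_c^\infty(B),\ |\nabla\varphi|\leq1\Big\}.
\]
It follows from Taylor's formula, because the last supremum is a norm on the polynomials of degree less than $m$. After rescaling to $B_x$, and since $g=\dv V$, it gives
\begin{equation}\label{interp}
\delta(x)^j|\nabla^jg(x)|\leq C\Big(\delta(x)^m\sup_{B_x}|\nabla^mg|+\delta(x)^{-1}\|V\|_{L^\infty(B_x)}\Big).
\end{equation}
By the case $j=m$ and \eqref{VB}, the right-hand side is at most $Cd(x)^{m-1}\omega(d(x))$.
\end{proof}

\subsection{Rest of the proof}
Let $m$ be finite, and let $v=T(g,V)$. We apply Proposition \ref{linear} with $\alpha=1/2$ and every $k$. By \eqref{VB} and Lemma \ref{estg}, $v$ is smooth in $\Omega$ and
\[
|\nabla^jv|\leq C_jd^{m-j}\omega(d)\qquad\text{for all }j\geq0.
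\]
Since $|\nabla^jg|\leq C_jd^{-j}$, the fields $w_t=-v/(1+tg)$ and $\p_tw_t$ satisfy the same estimates, uniformly in $t\in[0,1]$. By Lemma \ref{zero}(b), their extensions by zero are bounded in $\CC(\R^n)$ and have zero jet on $K$.

Lemma \ref{flow} and Remark \ref{regflow}, with $\rho=\det\nabla G$, now give a diffeomorphism $Y$ of class $\CC$. It is smooth in $\Omega$, it has the jet of the identity on $K$, and $\det\nabla G(Y)\det\nabla Y=1$ in $\Omega$. Thus $X=G\circ Y$ solves \eqref{pbext}.

If $\CC=C^\infty$, we take $G=F$, $\varepsilon=1/100$, and $V$ such that $\dv V=g$ and $|V|\leq\sigma(d)$. All the derivatives of $g$ are bounded in $\Omega$. Using \eqref{interp} with $m$ arbitrarily large, we see that they are $O(d^k)$ for every $k$. By \eqref{estT} the same is true for the derivatives of $v$, $w_t$ and $\p_tw_t$, and we conclude as before. This proves Proposition \ref{propB} and Theorem \ref{thB}. \qed

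\subsection{Whitney jets on a compact set}
Let $K_0$ be compact and let $d_0=\dist(\cdot,K_0)$. Consider an $\R^n$-valued Whitney jet of class $\CC$ on $K_0$. We assume that its part of order $0$ is injective and that its part of order $1$ has determinant $1$. By Whitney's theorem \cite{Whitney,Stein} it is the jet of a map $F$ of class $\CC$. Any such $F$ is an orientation-preserving diffeomorphism on a neighborhood of $K_0$.

\begin{corollary}\label{corW}
The jet extends to a volume-preserving diffeomorphism of class $\CC$ of a neighborhood of $K_0$ if and only if, for some $r>0$ and some gauge $\sigma$ for $\CC$,
\[
\left|\int(\det\nabla F-1)\varphi\right|\leq\int\sigma(d_0)|\nabla\varphi|\qquad\text{for all }\varphi\in C_c^\infty(\{0<d_0<r\}).
\]
In particular this condition does not depend on the choice of $F$.
\end{corollary}

\begin{proof}
Necessity follows from Lemma \ref{piola}, as above. For sufficiency we may assume that $r$ is small, and we repeat the preceding proof in $\Omega=\{0<d_0<r\}$. We have $d=d_0$ where $d_0\leq r/2$. The estimates on $V$, $g$ and $v$ are local, so they hold where $d_0<r/3$.

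We multiply $w_t$ by a smooth cut-off which equals $1$ near $K_0$ and is supported in $\{d_0<r/4\}$. Trajectories starting close enough to $K_0$ stay in the region where the cut-off equals $1$. Hence $X=G\circ Y$ has Jacobian $1$ near $K_0$.
\end{proof}

\begin{remark}
The condition can fail for a jet which preserves volume to infinite order, even if $\R^n\setminus K_0$ is connected. For large $k$, let $D_k\subset\R^2$ be the disc of center $(2^{-k},0)$ and radius $r_k=2^{-k-3}$, and let $a_k=e^{-k^2}$. Let $K_0$ consist of the origin and of the circles $\p D_k$, each deprived of an open arc of length $a_k$.

Fix $\eta\in C_c^\infty((\frac12,2))$ equal to $1$ near $1$. In polar coordinates on $2D_k$, let $F$ send $(r,\theta)$ to $\big(\sqrt{r^2+a_k\eta(r/r_k)},\theta\big)$, and let $F=\Id$ elsewhere. Then $F$ is a $C^\infty$-diffeomorphism, and $\det\nabla F-1$ vanishes to infinite order on $K_0$.

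Suppose that a Lipschitz map with Jacobian $1$ near $K_0$ agrees with $F$ on $K_0$. We test the identity of Lemma \ref{piola} with approximations of $\mathbf 1_{D_k}$, and find
\[
\pi a_k=\int_{D_k}(\det\nabla F-1)\leq C\int_{\p D_k}d_0\leq Ca_k^2.
\]
This is impossible for large $k$.
\end{remark}

\section{Geometric consequences}\label{secgeo}
\subsection{John domains}
Let $0<c\leq1$. A bounded domain $U$ is a \emph{$c$-John domain} if it has a point $x_0$ with the following property. Every $x\in U$ is joined to $x_0$ by a curve $\gamma$ in $U$, parametrized by arc length from $x$, such that $\dist(\gamma(s),\p U)\geq cs$. Bounded Lipschitz domains are John domains, and so is the interior of the von Koch snowflake.

\begin{lemma}\label{john}
Let $\Omega$ be bounded, and assume that all its components are $c$-John domains. Let $g$ have mean zero on each component, and let $|g|\leq\tau(d)$ with $\tau$ nondecreasing. Then
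\[
\left|\int g\varphi\right|\leq C(n,c)\int d\,\tau(5d/c)\,|\nabla\varphi|\qquad\text{for all }\varphi\in C_c^\infty(\Omega).
\]
\end{lemma}

The proof is given in Appendix B.

\begin{corollary}\label{corJ}
Let $\Omega$ be as in Lemma \ref{john}.
\begin{itemize}
\item[(a)] Under {\bf H1}--{\bf H2}, problem \eqref{pb} has a bi-Lipschitz solution if and only if $\int_Uf=|U|$ for each component $U$. Its bi-Lipschitz constant can then be bounded in terms of $n,c,\alpha,\Lambda,H$.
\item[(b)] In the setting of Theorem \ref{thB}, problem \eqref{pbext} is solvable if and only if $|F(U)|=|U|$ for each component $U$, and $\det\nabla F-1$ vanishes on $\p\Omega$ with its derivatives of order less than $m$ (of all orders if $\CC=C^\infty$).
\end{itemize}
\end{corollary}

\begin{proof}
The volume conditions are necessary by Theorems \ref{thA} and \ref{thB} and the last assertion of Lemma \ref{dual}. The condition on $\p\Omega$ is necessary by continuity.

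Conversely, in (a) we apply Lemma \ref{john} with $g=f-1$ and $\tau=\Lambda$, and then Proposition \ref{propA}. In (b) we take $g=\det\nabla F-1$ and $\tau(r)=\sup_{0<d\leq r}|g|+e^{-1/r}$. By Taylor's formula, $r\tau(5r/c)$ is a gauge for $\CC$, so \eqref{condB} holds.
\end{proof}

\subsection{The domains in which the Dacorogna--Moser theorem holds}
\begin{theorem}\label{thC}
For a bounded connected open set $\Omega\subset\R^n$, the following assertions are equivalent.
\begin{itemize}
\item[(a)] Problem \eqref{pb} has a bi-Lipschitz solution for every $f$ of mean $1$ which satisfies {\bf H1}--{\bf H2}.
\item[(b)] Problem \eqref{pb} has a Lipschitz solution for one function $f\in C(\overline\Omega)$ such that $f>1$ on $\p\Omega$.
\item[(c)] There is a constant $C$ such that, for all locally Lipschitz functions $\varphi$ on $\Omega$,
\[
\inf_{a\in\R}\int_\Omega|\varphi-a|\leq C\int_\Omega d\,|\nabla\varphi|.
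\]
\end{itemize}
If $n=2$ and $\Omega$ is simply connected, they hold if and only if $\Omega$ is a John domain.
\end{theorem}

\begin{proof}
If (c) holds and $f$ has mean $1$, then $\int(f-1)\varphi=\int(f-1)(\varphi-a)$ for all $a$. This gives \eqref{condA}, and hence (a). To deduce (b) from (a), take $f=1+t(1-|\Omega|b)$, where $b\in C_c^\infty(\Omega)$ has integral $1$ and $t>0$ is small.

Assume (b). By Lemmas \ref{piola} and \ref{dual}, inequality \eqref{condA} holds for all bounded locally Lipschitz functions. Choose a connected smooth open set $\Omega'\Subset\Omega$ and $c_0>0$ such that $f-1\geq c_0$ in $\Omega\setminus\Omega'$. Let $a$ be the mean of $\varphi$ on $\Omega'$. We test \eqref{condA} with $\min\{|\varphi-a|,M\}$ and let $M\to\infty$:
\[
c_0\int_{\Omega\setminus\Omega'}|\varphi-a|\leq A\int_\Omega d\,|\nabla\varphi|+\sup|f-1|\int_{\Omega'}|\varphi-a|.
\]
The Poincar\'e inequality in $\Omega'$, where $d$ is bounded below, yields (c).

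Finally, Jiang, Kauranen and Koskela \cite{JKK} proved that a bounded simply connected plane domain satisfies the inequality in (c) if and only if it is a John domain.
\end{proof}

\subsection{Bi-Lipschitz boundary values in the plane}
\begin{corollary}\label{corS}
Let $D$ be the unit disc, and let $\gamma:\p D\to\R^2$ be a positively oriented $L$-bi-Lipschitz embedding which encloses the area $\pi$. Then $\gamma$ extends to an area-preserving $C(L)$-bi-Lipschitz embedding of $\overline D$.
\end{corollary}

\begin{proof}
Here $\Omega=D$, and all constants depend only on $L$. By Tukia's theorem \cite{Tukia}, $\gamma$ extends to a $C$-bi-Lipschitz homeomorphism $G$ of the plane. Let $\Phi:D\to G(D)$ be conformal. Then $h=\Phi^{-1}\circ G$ is a $C$-quasiconformal homeomorphism of $D$.

Let $\mathcal E(h)$ be the Douady--Earle extension of its boundary values \cite{DE}. It is a homeomorphism of $\overline D$ and a diffeomorphism of $D$. The operator $\mathcal E$ commutes with composition by automorphisms of $D$ on both sides. It is continuous from the uniform topology on $\p D$ to the topology of $C^\infty(D)$. We set $F=\Phi\circ\mathcal E(h)$ in $D$, and $F=G$ elsewhere.

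Given $x\in D$, choose automorphisms $S_1,S_2$ of $D$ with $S_1(0)=x$ and $S_2(0)=h(x)$. The maps $\tilde h=S_2^{-1}\circ h\circ S_1$ belong to the compact family of $C$-quasiconformal homeomorphisms of $D$ which fix $0$. Hence $\mathcal E(\tilde h)(0)$ stays in a compact subset of $D$. At the origin, the first two derivatives of $\mathcal E(\tilde h)$ are bounded and its Jacobian is bounded below.

We apply Koebe's distortion theorems to $\Phi\circ S_2$, noting that
\[
|(\Phi\circ S_2)'(0)|\approx\dist\big(G(x),\p G(D)\big)\approx d(x).
\]
Since $F=(\Phi\circ S_2)\circ\mathcal E(\tilde h)\circ S_1^{-1}$, we obtain
\[
|\nabla F(x)|+|\nabla F(x)^{-1}|+d(x)|\nabla^2F(x)|\leq C.
\]
Lemma \ref{zero}(a), applied to $F-G$ and to $F^{-1}-G^{-1}$, shows that $F$ is $C$-bi-Lipschitz. Its Jacobian $f$ satisfies {\bf H1}--{\bf H2} in $D$ and has mean $1$. If $X$ is given by Corollary \ref{corJ}(a), then $F\circ X^{-1}$ is the required extension.
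\end{proof}

\section{Appendix A: The partition of unity and the extension by zero}
\subsection{The partition of unity}
Choose a maximal family of points $x_i\in\Omega$ such that the balls $\frac1{10}B_i$ are disjoint. For each $x\in\Omega$ the ball $\frac1{10}B_x$ meets one of them. Since $\delta$ is $\frac1{100}$-Lipschitz, $x$ then lies in the corresponding ball $\frac12B_i$.

If $4B_i$ meets $B_x$, then $|\delta_i-\delta(x)|\leq(4\delta_i+\delta(x))/100$. Hence $0.9\leq\delta_i/\delta(x)\leq1.1$ and $B_i\subset8B_x$. A comparison of volumes bounds the number of such indices by $C(n)$. In the same way, if $B_i$ meets $B_j$, then $\delta_j\leq1.1\,\delta_i$ and $\overline{B_j}\subset4B_i$.

Let $\zeta_i\in C_c^\infty(B_i)$ be rescaled copies of a fixed nonnegative bump function, with $\zeta_i=1$ on $\frac12B_i$. Then $\chi_i=\zeta_i/\sum_j\zeta_j$ satisfies \eqref{partition}.

\subsection{Proof of Lemma \ref{zero}}
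(a) If the segment $[x,y]$ lies in $\Omega$, we integrate $\nabla u$ along it. Otherwise it meets $K$, so that $d(x)+d(y)\leq|x-y|$, and we use the bound on $u$.

(b) For $j<m$, the function $\nabla^ju$ is $o(d)$ near $K$. Its extension by zero is therefore differentiable at the points of $K$, with zero derivative. The extension of $\nabla^mu$ is continuous. Thus $u\in C^m(\R^n)$, with zero jet on $K$.

If $|x-y|>d(x)/2$, then $d(x)$ and $d(y)$ are at most $3|x-y|$. In that case
\[
|\nabla^mu(x)-\nabla^mu(y)|\leq2M\omega(3|x-y|)\leq6M\omega(|x-y|).
\]
The other case is \eqref{locmod}. The last assertion follows from the mean value inequality, since $|x-y|\,\omega(d(x))/d(x)\leq\omega(|x-y|)$ when $|x-y|\leq d(x)$. \qed

\section{Appendix B: Proof of Lemma \ref{john}}
We average along John curves, as in \cite{ADM,DD}. It suffices to consider one component $U$, on which $d=\dist(\cdot,\p U)$. Let $x\in U$, and let $\gamma$ be its John curve. The length of $\gamma$ is at most $S=d(x_0)/c$. We prolong $\gamma$ by the constant value $x_0$ up to $s=S$, so that $d(\gamma(s))\geq cs$ on $[0,S]$.

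Let $a(s)$ be the mean of $\varphi$ on the ball $B(s)=B(\gamma(s),cs/2)$. Then $a(0^+)=\varphi(x)$, the number $a(S)$ does not depend on $x$, and
\[
|a'(s)|\leq Cs^{-n}\int_{B(s)}|\nabla\varphi|.
\]
If $y\in B(s)$, then $|x-y|\leq2s\leq4d(y)/c$. Integrating in $s$, we get
\[
|\varphi(x)-a(S)|\leq C\int_{\{y\in U:\ |x-y|\leq4d(y)/c\}}\frac{|\nabla\varphi(y)|}{|x-y|^{n-1}}\,dy.
\]
On this set of integration $d(x)\leq5d(y)/c$, so that $|g(x)|\leq\tau(5d(y)/c)$. Since $\int_Ug=0$, Fubini's theorem gives
\[
\left|\int_Ug\varphi\right|\leq\int_U|g|\,|\varphi-a(S)|\leq C\int_Ud(y)\,\tau\big(5d(y)/c\big)\,|\nabla\varphi(y)|\,dy,
\]
which is the desired inequality. \qed

\end{document}
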